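\documentclass[11pt]{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{tikz}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{theoremintro}{Theorem}
\renewcommand{\thetheoremintro}{\Alph{theoremintro}}
\newtheorem{corollaryintro}[theoremintro]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{The failure of Rips' theorem for \\ free actions on products of real trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We construct a finitely generated group which acts freely on a product of two real trees, with quasi-isometrically embedded orbits, and which fixes a point whenever it acts on a CAT(0) cube complex. Thus Rips' theorem on finitely generated groups acting freely on real trees does not extend to median spaces of rank two, even in its weakest form. The group is simple and is a product of finitely many cyclic subgroups. A variant of the construction gives a free action with dense orbits.

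The groups are direct limits of fundamental groups of non-positively curved square complexes with smaller and smaller squares. Relations are imposed by attaching right-angled hexagons, in such a way that the distortion of the orbits stays uniformly bounded.
\end{abstract}

\tableofcontents

\section{Introduction}

Median spaces of finite rank are related to finite-dimensional CAT(0) cube complexes in the way that $\R$-trees are related to simplicial trees. Much of the usefulness of $\R$-trees comes from the fact that a sufficiently good action on one of them can be traded for an action on a simplicial tree, and a basic problem about median spaces is whether this remains true in higher rank. We will show that, for finitely generated groups, it fails already for a product of two $\R$-trees, and for actions which are both free and undistorted.

Products of trees carry the $\ell^1$ metric, which makes them median, and all our actions on them are by isometries which preserve each factor. An action is \textit{proper} if the set of elements which move a given point by at most $r$ is finite for every $r$. An action of a finitely generated group is \textit{undistorted} if its orbit maps are quasi-isometric embeddings.

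\paragraph{Rips' theorem and median spaces.}

By Rips' theorem \cite{GLP,BF}, the finitely generated groups which act freely on $\R$-trees are free products of free abelian groups and surface groups. In particular, they all act freely and cocompactly on CAT(0) cube complexes. Finitely generated groups also inherit simplicial splittings from many actions which are not free \cite{Guirardel}. Some restriction on the action is needed: Minasyan \cite{Minasyan} constructed finitely generated groups which fix a point in every simplicial tree but not in every $\R$-tree.

Chatterji, Dru\c{t}u and Haglund asked whether there are theorems of this type for median spaces \cite[Question~1.11]{CDH}. In infinite rank the answer is negative. Chatterji--Dru\c{t}u \cite{CD} showed that irreducible uniform lattices in products of at least two groups $SO(n,1)$ act geometrically on median spaces, although they fix a point in every finite-dimensional CAT(0) cube complex \cite{CFI}. In finite rank the evidence pointed the other way. Fioravanti showed that these lattices also fix a point in median spaces of finite rank, and extended the cubical Tits alternative and superrigidity theorems to such spaces \cite{Fio18,Fio19}. Casals-Ruiz and Kazachkov \cite{CRK} proved a version of Rips' theorem for finitely generated groups acting freely on real cubings, under additional hypotheses modelled on special cube complexes.

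The least one could ask of a Rips theorem in finite rank is that an infinite finitely generated group with a free proper action should have \textit{some} action without a fixed point on \textit{some} CAT(0) cube complex. Our main result is that this is false.

\begin{theoremintro} \label{thm: A}
There exists an infinite finitely generated group $G$ with a free undistorted action on a product of two complete $\R$-trees, such that every action of $G$ by automorphisms on a CAT(0) cube complex, of finite or infinite dimension, has a global fixed point.
\end{theoremintro}

The fixed point property in the theorem is known as property FW \cite{Cornulier}. The group $G$ has the Haagerup property \cite{CDH} and asymptotic dimension at most two. Replacing the $\ell^1$ metric by the $\ell^2$ metric gives a free undistorted action of $G$ on a complete two-dimensional CAT(0) space. We will see that $G$ nevertheless fixes a point in every CAT(0) polyhedral complex with finitely many shapes of cells.

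\paragraph{An embedding theorem.}

Theorem~\ref{thm: A} is the case $\Lambda = \{1\}$ of the following result, which shows that such groups are plentiful.

\begin{theoremintro} \label{thm: B}
Let $\Lambda$ be a countable group acting on simplicial trees $S_1, S_2$, such that the action on $S_1 \times S_2$ is free and each $S_i$ is spanned by the orbit of a vertex. Then there exist a group $G \geq \Lambda$, a free action of $G$ on a product $T_1 \times T_2$ of complete $\R$-trees, and $\Lambda$-equivariant isometric embeddings $S_i \hookrightarrow T_i$, such that the following hold.
\begin{itemize}
\item[i.] $G$ is a product $\la s_1 \ra \la s_2 \ra \cdots \la s_{22} \ra$ of infinite cyclic subgroups. Each $s_j$ is one of four elements $a,b,c,d$, and these have roots of every order in $G$.
\item[ii.] If $f,g \in G - \{1\}$ then $f$ is a product of five conjugates of $g$. In particular $G$ is simple.
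\item[iii.] $G$ has a global fixed point whenever it acts by cellular isometries on a CAT(0) cube complex, or on a piecewise Euclidean or piecewise hyperbolic CAT(0) complex with finitely many shapes of cells.
\end{itemize}
Moreover, one can arrange for either one of the following to hold.
\begin{itemize}
\item[(P)] If the action of $\Lambda$ is proper then so is the action of $G$. If $\Lambda$ is finitely generated and its action is undistorted then the action of $G$ is undistorted.
\item[(D)] The orbits of $G$ are dense in $T_1 \times T_2$.
\end{itemize}
In each case there are $2^{\aleph_0}$ pairwise non-isomorphic such groups $G$.
\end{theoremintro}

\paragraph{Actions with dense orbits.}

Azuelos \cite{Azuelos} constructs free transitive actions on products of $\R$-trees, and asks whether a simple group can act freely and coboundedly on such a product, as the groups of Burger--Mozes \cite{BM} do in the simplicial case. She also considers BMW groups, that is, groups acting freely and transitively on the vertices of a product of two locally finite trees. She shows that those which have a positive presentation embed in groups acting freely, with dense orbits, on a product of two $\R$-trees. Her groups are constructed as direct unions of BMW groups. Case (D) shows that positivity is not needed, and that the ambient group can be taken to be both simple and finitely generated.

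\begin{corollaryintro}
Every torsion-free BMW group embeds in a finitely generated simple group which acts freely, with dense orbits, on a product of two complete $\R$-trees. The original product of trees embeds isometrically and equivariantly in the new one.
\end{corollaryintro}

\paragraph{A strategy for ruling out cubical actions.}

An element with roots of every order can act on an $\R$-tree by a translation. On a CAT(0) cube complex it must be elliptic, because translation lengths there are integers after one subdivision \cite{Haglund}. If a group is a product of finitely many cyclic subgroups generated by such elements, then all its cubical actions have bounded orbits. This is Cornulier's argument for $SL_2(\Z[\sqrt{2}])$ \cite[Example~6.A.8]{Cornulier}, with divisibility in place of distortion.

The difficulty is to obtain such a product decomposition while keeping a free proper action. We impose the relations one at a time, as Muranov did in his construction of boundedly generated and boundedly simple groups \cite{Muranov}, and we obtain the $\R$-trees as limits of simplicial trees, as in \cite{Minasyan}. We work throughout with Wise's VH complexes \cite{Wise-thesis,Wise-CSC}. As in Wise's version of the Rips construction \cite{Wise-incoherent}, a relation can be imposed by attaching a right-angled polygon, provided that its corners have not been used before.

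Three further ingredients are needed. First, a bounded generation relation only involves a fixed finite alphabet, so the available corners would soon run out. We solve this by attaching a single flat quadrant at the outset. It provides infinitely many unused corners, each of which costs only two more cyclic factors (Section~\ref{sec: initial}). Second, we need to insert an arbitrary group element, of arbitrary rational length, into a relator. We do so by straightening it into a vertical path followed by a horizontal path, and by using hexagons, whose side lengths need not satisfy any equation (Section~\ref{sec: attaching}). Third, the distortion created by infinitely many relations must not accumulate. We show that one and the same linear bound survives every step (Section~\ref{sec: distortion}).

\begin{remark}
Our groups are not finitely presented (Remark~\ref{rem: not fp}). Chatterji--Dru\c{t}u \cite[Section~1.d]{CD} ask for Rips-type theorems for stable, for instance proper, actions of \textit{finitely presented} groups on median spaces of finite rank. We do not settle that question. Theorem~\ref{thm: A} shows that any positive answer must use finite presentability, which is not needed for free actions in rank one.
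\end{remark}

\section{Preliminaries}

\subsection{Real trees} \label{sec: trees}

We use the following facts, which can be found in \cite[Sections~2.4 and 3.1]{Chiswell}. Let $g$ be an isometry of an $\R$-tree $T$ and let $p \in T$. If $g$ fixes a point then $d(p,g^2p) \leq d(p,gp)$. Otherwise $g$ translates along an axis, and $d(p,g^2p) > d(p,gp)$.

The metric of an $\R$-tree satisfies the \textit{four point condition}
\[ d(w,x) + d(y,z) \leq \max\{d(w,y) + d(x,z), \; d(w,z) + d(x,y)\}. \]
Conversely, suppose that $d$ is a left-invariant pseudometric on a group $G$ which satisfies this condition. Then $G$ acts by isometries on a complete $\R$-tree $T$ with a base point $p$, such that the distance from $fp$ to $gp$ is $d(f,g)$ and the union of the segments $[p,gp]$ is dense in $T$.

\subsection{Fixed points}

\begin{proposition} \label{prop: fixed points}
Suppose that $G = \la s_1 \ra \cdots \la s_n \ra$ and that each $s_j$ has roots of every order in $G$. Then $G$ satisfies Item iii of Theorem~\ref{thm: B}.
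\end{proposition}
\begin{proof}
Let $G$ act on a complex $K$ as in the statement and let $x \in K$ be a vertex. The stable translation length $\tau(g) = \lim_m d(x,g^m x)/m$ satisfies $\tau(g^k) = k\tau(g)$ for $k \geq 1$.

If $K$ is a cube complex, pass to its cubical subdivision and let $d$ be the combinatorial metric. By \cite{Haglund}, each automorphism then either fixes a vertex or translates a combinatorial geodesic by a positive integer. If $K$ has finitely many shapes, let $d$ be the CAT(0) metric, which is complete. By \cite{Bridson}, the cellular isometries of $K$ are semisimple and their translation lengths form a discrete subset of $[0,\infty)$. In both cases there is $\varepsilon > 0$ such that every $g \in G$ with $\tau(g) < \varepsilon$ fixes a point.

This applies to a root of $s_j$ of large order, so $s_j$ fixes a point and $\la s_j \ra x$ is bounded. Since $d(x, s_1^{m_1} \cdots s_n^{m_n} x) \leq \sum_j d(x, s_j^{m_j}x)$, the orbit $Gx$ is bounded. A bounded orbit implies a fixed point, by Gerasimov's theorem in the first case \cite{Gerasimov} (see also \cite{Cornulier}) and by \cite[Corollary~II.2.8]{BH} in the second.
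\end{proof}

\subsection{VH complexes}

A \textit{VH complex} is a connected square complex $X$ whose edges are divided into two \textit{types}, horizontal and vertical, such that the types alternate around every square. We do not assume that $X$ is locally finite. All the edges of $X$ have the same length $1/N$, for some integer $N \geq 1$. We can \textit{subdivide} $X$ by cutting each edge into $k$ equal parts and each square into $k^2$ squares, without rescaling, and we do this freely.

A \textit{path} is an edge path in some subdivision of $X$. We write $\ell_1(\gamma)$ and $\ell_2(\gamma)$ for the total lengths of the horizontal and of the vertical edges of a path $\gamma$, and $\ell(\gamma) = \ell_1(\gamma) + \ell_2(\gamma)$. A path is \textit{horizontal} or \textit{vertical} if all its edges are, and it is \textit{reduced} if no edge is followed by its inverse. Trivial paths are allowed. Our complexes have a base vertex $o$, and a \textit{loop} is a path from $o$ to $o$.

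\begin{definition}[Germs, corners, turns]
A \textit{germ} at a vertex $p$ is an oriented edge starting at $p$, considered up to subdivision. The initial germ of a non-trivial path $\gamma$ is denoted by $[\gamma]$. A \textit{corner} is a pair consisting of a horizontal germ and a vertical germ at the same vertex. Each of the four angles of a square \textit{fills} a corner, and a corner is \textit{open} if it is not filled. A \textit{turn} of a path is a pair of consecutive edges $e,e'$ of different types. It \textit{passes through} the corner $\{[e^{-1}],[e']\}$.

We say that $X$ is \textit{non-positively curved} if no corner is filled more than once.
\end{definition}

Vertex links are bipartite graphs, so this is Gromov's link condition. It is unaffected by subdivision. It implies that the universal cover $\widetilde{X}$ is a complete CAT(0) space \cite[Chapters~I.7 and II.5]{BH}, and in particular that $X$ is aspherical.

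\begin{definition}
A loop is \textit{straight} if it has the form $VH$, where $V$ is a reduced vertical path and $H$ is a reduced horizontal path.
\end{definition}

The next lemma is standard; compare \cite{Wise-CSC}.

\begin{lemma} \label{lem: two trees}
Let $X$ be a non-positively curved VH complex. Then $\pi_1(X)$ acts on two metric simplicial trees with base points $p_1,p_2$, such that the functions $|g|_i = d(p_i, gp_i)$ have the following properties.
\begin{itemize}
\item[(i)] If a loop $\gamma$ represents $g$ then $|g|_i \leq \ell_i(\gamma)$, with equality if $\gamma$ is straight.
\item[(ii)] If $g \neq 1$ then $|g^2|_i > |g|_i$ for some $i \in \{1,2\}$.
\end{itemize}
\end{lemma}
\begin{proof}
Each hyperplane of $\widetilde{X}$ is convex and separates $\widetilde{X}$ into two components, and the number of edges in a shortest edge path between two vertices is the number of hyperplanes which separate them \cite{Sageev}. The hyperplanes dual to horizontal edges are pairwise disjoint, so they are dual to a tree, and the same holds for vertical edges. Give the edges of these trees the same length as those of $X$. Subdividing $X$ merely subdivides the trees. Let $p_1,p_2$ be the images of a lift of $o$.

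The inequality in (i) is clear. Two distinct germs of the same type are at distance at least $\pi$ in the link. So a reduced horizontal or vertical path lifts to a CAT(0) geodesic, and crosses each hyperplane at most once. This gives the equality.

If $g \neq 1$ then $g$ has no fixed point in $\widetilde{X}$, so its orbits there are unbounded. The vertex set of $\widetilde{X}$, with the path metric of the 1-skeleton, embeds isometrically in the product of the two trees. Hence $g$ has no fixed point in one of the trees, which proves (ii).
\end{proof}

\section{Attaching squares and hexagons} \label{sec: attaching}

Throughout this section, $X$ is a non-positively curved VH complex.

\subsection{Straightening}

Given an open corner of $X$, we can attach a square along two adjacent sides so as to fill that corner. The other two sides and the fourth vertex are new. We call this an \textit{expansion}. It does not change the fundamental group. The other three angles of the new square fill distinct corners, each of which involves a new edge, so the result is non-positively curved.

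\begin{lemma} \label{lem: straightening}
Let $g \in \pi_1(X)$. After finitely many expansions, $g$ is represented by a straight loop.
\end{lemma}
\begin{proof}
Represent $g$ by an edge path. Suppose that a horizontal edge is immediately followed by a vertical one. After an expansion if necessary, these are two sides of a square, and we replace them by the other two sides. This exchanges two adjacent entries in the sequence of types, so it decreases by one the number of pairs consisting of a horizontal edge and a later vertical edge. After finitely many steps all the vertical edges come first. Now cancel any backtracks.
\end{proof}

We refer to this process as \textit{straightening} $g$. Note that a straight loop remains straight in any larger VH complex.

\subsection{Hexagons}

Suppose that $X$ contains an embedded horizontal loop $c$ and an embedded vertical loop $d$, both of length 1. For $k \in \Z/6\Z$, let $e_k = c$ if $k$ is even and $e_k = d$ if $k$ is odd.

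\begin{definition}
Let $\kappa = (\kappa_0, \dots, \kappa_5)$ be a sextuple of loops. A \textit{convex turn} of $\kappa$ is a turn of one of the paths $e_k \kappa_k e_{k+1}$ whose first edge has the type of $e_k$. We say that $\kappa$ is \textit{attachable} if these six paths are reduced and the convex turns pass through pairwise distinct open corners. We set $\delta(\kappa) = \max\{1, \sum_k \ell(\kappa_k)\}$ and, for an integer $L \geq 1$,
\[ \rho(\kappa,L) = c^L \kappa_0 \, d^L \kappa_1 \, c^L \kappa_2 \, d^L \kappa_3 \, c^L \kappa_4 \, d^L \kappa_5. \]
\end{definition}

\begin{proposition} \label{prop: hexagon}
Let $\kappa$ be attachable and let $L \geq 20\,\delta(\kappa)$ be an integer. After subdividing $X$, one can attach a finite VH complex $D$, homeomorphic to a disc, along $\rho(\kappa,L)$ so that the following hold.
\begin{itemize}
\item[(i)] The resulting VH complex $X \cup D$ is non-positively curved.
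\item[(ii)] The only corners of $X$ filled by squares of $D$ are those of the convex turns.
\item[(iii)] If two points of $\partial D$ are joined by a path in $D$ of length $r < L/3$, then they are joined by an arc of $\partial D$ of length at most $r$.
\end{itemize}
\end{proposition}

We call this operation \textit{attaching a hexagon}.

\begin{proof}
Write $\delta = \delta(\kappa)$. For a path $\gamma$, let $\ell^{(k)}(\gamma)$ be the total length of those edges which have the type of $e_k$. Define
\[ \lambda_k = L + \ell^{(k)}(\kappa_{k-1}) + \ell^{(k)}(\kappa_k), \qquad n_k = \tfrac{1}{2}(\lambda_{k-1} + \lambda_{k+1} - \lambda_{k+3}). \]
Then $n_{k-1} + n_{k+1} = \lambda_k$, and $n_k \geq (L - \delta)/2$ because $L \leq \lambda_j \leq L + \delta$ for all $j$. Let
\[ w_k = n_{k-1} - \ell^{(k)}(\kappa_{k-1}), \qquad u_k = n_{k+1} - \ell^{(k)}(\kappa_k). \]
Then $w_k + u_k = L$ and $w_k, u_k \geq (L - 3\delta)/2 \geq L/3$. These numbers are rational, so after subdividing we can assume that they, and the $n_k$, are multiples of the edge length and that the $\kappa_k$ are edge paths.

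Cut the subpath $e_k^L$ of $\rho(\kappa,L)$ into an initial part of length $w_k$ and a terminal part of length $u_k$. Let $\sigma_k$ consist of the terminal part of $e_k^L$, followed by $\kappa_k$, followed by the initial part of $e_{k+1}^L$. Then $\sigma_0 \cdots \sigma_5$ is a cyclic permutation of $\rho(\kappa,L)$, and
\[ \ell^{(k)}(\sigma_k) = n_{k+1}, \qquad \ell^{(k+1)}(\sigma_k) = n_k. \]

Let $(t_k)_{k \in \Z/6\Z}$ be the coordinates on $\R^6$. In the $(t_k,t_{k+1})$-plane, draw $\sigma_k$ as a staircase from $(n_k,0)$ to $(0,n_{k+1})$: an edge of the type of $e_k$ increases $t_{k+1}$, and an edge of the other type decreases $t_k$. The staircase meets the axes only at its endpoints, so together with them it bounds a disc $D_k$ tiled by squares (see Figure~\ref{fig: sector}). Declare the edges parallel to the $t_j$-axis to be vertical if $j$ is even and horizontal if $j$ is odd. This agrees with the types along the staircases.

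The discs $D_{k-1}$ and $D_k$ meet along the segment $[0,n_k]$ of the $t_k$-axis, and non-consecutive discs meet only at the origin. So $D = \bigcup_k D_k$ is a VH disc whose boundary is the union of the six staircases. We attach it to $X$ along $\sigma_0 \cdots \sigma_5$.

\begin{figure}
\centering
\begin{tikzpicture}[scale=0.5]
\fill[gray!20] (0,0)--(7,0)--(7,5)--(6.2,5)--(6.2,6.1)--(5,6.1)--(5,7)--(0,7)--cycle;
\draw[->] (0,0)--(8.5,0) node[right] {$t_k$};
\draw[->] (0,0)--(0,8.3) node[above] {$t_{k+1}$};
\draw[very thick] (7,0)--(7,5)--(6.2,5)--(6.2,6.1)--(5,6.1)--(5,7)--(0,7);
\fill (7,5) circle (5pt); \fill (6.2,6.1) circle (5pt); \fill (5,7) circle (5pt);
\node at (3,3) {$D_k$};
\node[below] at (7,0) {$n_k$}; \node[left] at (0,7) {$n_{k+1}$};
\node[right] at (7,2.5) {$e_k$}; \node[above] at (2.5,7) {$e_{k+1}$};
\node at (7.2,6.8) {$\kappa_k$};
\end{tikzpicture}
\caption{One of the six sectors of a hexagon. The dots are the convex turns.}
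\label{fig: sector}
\end{figure}

The angles of squares of $D$ which have both sides in $\partial D$ are exactly those at the convex turns. By assumption they fill distinct corners which were open in $X$. Every other angle has a side which is an interior edge of $D$, and so is not an edge of $X$. This proves (ii).

Let $\xi$ be the germ of an interior edge at a vertex $p$ of $D$. A corner of $X \cup D$ which contains $\xi$ can only be filled by the two angles at $p$ adjacent to $\xi$. The other sides of these two angles are distinct germs in $D$. If they were identified in $X \cup D$, then they would be the two germs of $\partial D$ at $p$, and the attaching path would backtrack at $p$. This is impossible because $\rho(\kappa,L)$ is cyclically reduced, which proves (i).

Now let $p,q \in \partial D$ be as in (iii), so their $\ell^1$ distance in $\R^6$ is at most $r$. A point of $\sigma_k$ with $t_{k+1} < L/3$ lies on the first segment of the staircase, and so has $t_k = n_k \geq L/3$. Similarly, a point of $\sigma_k$ with $t_k < L/3$ lies on the last segment. In particular $t_k(p) \geq L/3$ for some $k$. Then $t_k(q) > 0$, so $p,q \in \sigma_{k-1} \cup \sigma_k$.

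If $p$ and $q$ lie on the same staircase then the arc between them is monotone in each coordinate, so its length is at most $r$. Otherwise, up to exchanging the two points, $p \in \sigma_{k-1}$ and $q \in \sigma_k$. Then $t_{k+1}(p) = t_{k-1}(q) = 0$, so $t_{k-1}(p) + t_{k+1}(q) \leq r < L/3$. Hence $p$ is on the last segment of $\sigma_{k-1}$ and $q$ is on the first segment of $\sigma_k$. The arc between them has length $t_{k-1}(p) + t_{k+1}(q) \leq r$.
\end{proof}

\section{Imposing relations} \label{sec: relations}

From now on, $\Lambda, S_1, S_2$ are as in Theorem~\ref{thm: B}. The edges of $S_i$ have length 1, and $y = (y_1,y_2)$ is a vertex such that $\Lambda y_i$ spans $S_i$.

\subsection{The initial complex} \label{sec: initial}

The quotient $Y = \Lambda \backslash (S_1 \times S_2)$ is a non-positively curved VH complex, in which the edges coming from $S_1$ are horizontal. Let $o$ be the image of $y$. At $o$, attach two horizontal loops $a,c$ and two vertical loops $b,d$, all of length 1.

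Let $Q = [0,\infty)^2$, tiled by unit squares. Attach $Q$ along its boundary so that, for each integer $i \geq 1$, the segment from $(i,0)$ to $(0,0)$ is mapped to $a^i$ and the segment from $(0,0)$ to $(0,i)$ is mapped to $b^i$. Call the resulting VH complex $X_0$. Since $Q$ deformation retracts to its boundary,
\[ F := \pi_1(X_0) = \Lambda * F(a,b,c,d). \]

\begin{definition}[Markers]
For $i \geq 1$, let $v_i$ be the vertical path in $Q$ from $(i,0)$ to $(i,i)$ and let $h_i$ be the horizontal path from $(i,i)$ to $(0,i)$. The $i$th \textit{marker} is the loop $z_i = v_ih_i$ in $X_0$. It represents $a^ib^i$ and has length $2i$.
\end{definition}

The germs $[v_i]$ and $[h_i^{-1}]$ at $o$ are pairwise distinct. The corners at $o$ which are filled by $Q$ are $\{[a^{-1}],[b]\}$, $\{[a^{\pm 1}],[v_i]\}$ and $\{[h_i^{-1}],[b^{\pm 1}]\}$, and each is filled once. So $X_0$ is non-positively curved.

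\begin{definition}[Stages]
A \textit{stage} is a non-positively curved VH complex obtained from a subdivision of $X_0$ by adding finitely many cells. An index $i$ is \textit{unused} in a stage if the four corners $\{[c^{\pm 1}],[v_i]\}$ and $\{[h_i^{-1}],[d^{\pm 1}]\}$ are open. We call these the \textit{corners of index $i$}.
\end{definition}

Every index is unused in $X_0$, so all but finitely many indices are unused in any stage. By a \textit{word} we always mean a word in $a^{\pm 1}, b^{\pm 1}, c^{\pm 1}, d^{\pm 1}$.

\subsection{Bounded generation}

For a finite set $I$ of indices, let $M(I) = 2 + 2\sum_{i \in I} i$.

\begin{lemma} \label{lem: express}
There are $s_1, \dots, s_{22} \in \{a,b,c,d\}$ with the following property. Let $X$ be a stage, let $\gamma$ be a straight loop in $X$ and let $I$ be a set of seven unused indices. Then one can attach a hexagon to $X$ so that:
\begin{itemize}
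\item[(i)] $\gamma$ becomes homotopic to a word $s_1^{m_1} \cdots s_{22}^{m_{22}}$;
\item[(ii)] if $\ell(\gamma) \geq M(I)$ then this word has length at most $250\,\ell(\gamma)$;
\item[(iii)] every corner of $X$ which is filled by the hexagon is a corner of index $i$ for some $i \in I$.
\end{itemize}
\end{lemma}
\begin{proof}
Write $\gamma = VH$ and $I = \{i_1, \dots, i_7\}$. Choose $\varepsilon, \eta \in \{1,-1\}$ such that $d^\varepsilon V$ and $Hc^\eta$ are reduced, and let
\[ \kappa = \big( z_{i_1} d^\varepsilon V H c^\eta z_{i_2}, \;\; z_{i_3}^{-1}, \;\; z_{i_4}, \;\; z_{i_5}^{-1}, \;\; z_{i_6}, \;\; z_{i_7}^{-1} \big). \]
The path $c\kappa_0 d$ is the concatenation of the non-trivial reduced paths
\[ c, \quad v_{i_1}, \quad h_{i_1}, \quad d^\varepsilon V, \quad Hc^\eta, \quad v_{i_2}, \quad h_{i_2}, \quad d, \]
which are alternately horizontal and vertical. So it is reduced, and its convex turns pass through
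\[ \{[c^{-1}],[v_{i_1}]\}, \quad \{[h_{i_1}^{-1}],[d^\varepsilon]\}, \quad \{[c^{-\eta}],[v_{i_2}]\}, \quad \{[h_{i_2}^{-1}],[d]\}. \]
The convex turns of $c z_i d$ pass through $\{[c^{-1}],[v_i]\}$ and $\{[h_i^{-1}],[d]\}$. Those of $d z_i^{-1} c$ pass through $\{[h_i^{-1}],[d^{-1}]\}$ and $\{[c],[v_i]\}$. These fourteen corners are distinct and have their indices in $I$, so $\kappa$ is attachable.

We have $\delta(\kappa) = \ell(\gamma) + M(I)$. Apply Proposition~\ref{prop: hexagon} with $L = \lceil 20\,\delta(\kappa) \rceil$. Item (iii) follows from Proposition~\ref{prop: hexagon}(ii). In the new fundamental group,
\[ \gamma^{-1} = c^\eta \, z_{i_2} \, d^L \, z_{i_3}^{-1} \, c^L \, z_{i_4} \, d^L \, z_{i_5}^{-1} \, c^L \, z_{i_6} \, d^L \, z_{i_7}^{-1} \, c^L \, z_{i_1} \, d^\varepsilon. \]
Substituting $z_i = a^ib^i$ and inverting, we obtain a product of 22 powers of letters. The sequence of letters does not depend on any choices, which proves (i). The length of this word is $6L + M(I) \leq 120\,\ell(\gamma) + 121M(I) + 6$. As $M(I) \geq 6$, this gives (ii).
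\end{proof}

We refer to this process as \textit{expressing} $\gamma$. By (iii), the unused indices outside $I$ remain unused.

\subsection{Roots}

Let $X$ be a stage, let $s \in \{a,b,c,d\}$, and let $k \geq 2$ and $m \geq 1$ be integers. The \textit{root cylinder} of order $k$ and height $m$ is
\[ Z = \big( \R/\Z \times [0,m] \big) \big/ \big( (t,m) \sim (t + 1/k, m) \big). \]
Attach its bottom circle $\R/\Z \times \{0\}$ isometrically to the loop $s$, with $(0,0)$ mapped to $o$. After subdividing, $X \cup Z$ is a VH complex, in which the circles of $Z$ have the type of $s$.

The link of a vertex on the top circle is the complete bipartite graph $K_{2,k}$. At a vertex of the bottom circle we have added one new germ, and filled once each of the two corners which it forms with the germs of $s$. So $X \cup Z$ is a stage, and no corner of $X$ has been filled. Its fundamental group is obtained from $\pi_1(X)$ by adding a generator $r$ of $\pi_1(Z) \cong \Z$ and the relation $r^k = s$.

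\begin{lemma} \label{lem: roots}
Let $X$ be a stage, $s \in \{a,b,c,d\}$ and $k \geq 2$. One can attach a root cylinder of order $k$ and some height $m$ along $s$, and then $k-1$ hexagons, so that each $r^j$ with $0 < j < k$ becomes equal to a word of length at most $250(2m+1)$.
\end{lemma}
\begin{proof}
Choose disjoint sets $I_1, \dots, I_{k-1}$ of seven unused indices. Then choose $m \geq \max_j M(I_j)$ and attach the cylinder. The element $r^j$ is represented by the loop which follows the bottom circle from $(0,0)$ to $(j/k,0)$, goes up to the point $(j/k,m) \sim (0,m)$, and comes down to $(0,0)$. The part after $(j/k,0)$ is reduced because $j/k \notin \Z$. So either this loop or its inverse is straight, and its length lies between $2m$ and $2m+1$. For each $j$ in turn, express the straight one using $I_j$.
\end{proof}

\subsection{Simplicity}

\begin{lemma} \label{lem: simple}
Let $X$ be a stage and let $f,g \in \pi_1(X) - \{1\}$. One can perform finitely many expansions, attach six new loops $x_0, \dots, x_5$ at $o$, and then attach eight hexagons, so that in the resulting fundamental group:
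\begin{itemize}
\item[(i)] each $x_k$ is equal to a word of length at most $250\,\ell(x_k)$;
\item[(ii)] $f$ is a product of five conjugates of $g$.
\end{itemize}
\end{lemma}
\begin{proof}
Straighten $f^{-1}$, $g$ and $g^{-1}$. Let $\gamma_0$ be a straight loop representing $f^{-1}$, let $\gamma_2 = \gamma_4$ be a straight loop representing $g$, and let $\gamma_1 = \gamma_3 = \gamma_5$ be the inverse of a straight loop representing $g^{-1}$. Thus $\gamma_k = P_kP_k'$, where $P_k$ is a reduced path of the type of $e_{k+1}$ and $P_k'$ is a reduced path of the type of $e_k$. They are not both trivial.

Choose disjoint sets $I_0, \dots, I_5$ of seven unused indices. For each $k \in \Z/6\Z$, attach at $o$ a new loop $x_k$ of the type of $e_k$ and of length $M(I_k)$. Then express each $x_k$ using $I_k$. This gives (i). Call the twelve germs $[x_k^{\pm 1}]$ \textit{new}, and call the germs which existed before the loops were attached \textit{old}. By Lemma~\ref{lem: express}(iii), every corner formed by two new germs, or by a new germ and an old germ, is still open.

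Define two sextuples by
\[ \kappa_k = x_k x_{k+1}, \qquad \kappa_k' = x_k \gamma_k x_{k+1}. \]
The paths $e_k\kappa_ke_{k+1}$ and $e_k\kappa'_ke_{k+1}$ are reduced. The convex turns of $\kappa$ pass through the corners $\{[x_k^{-1}],[x_{k+1}]\}$. Those of $\kappa'$ pass through $\{[x_k^{-1}],[P_k]\}$ when $P_k$ is non-trivial, and through $\{[P_k'^{-1}],[x_{k+1}]\}$ when $P_k'$ is non-trivial. In each of these two lists, no new germ occurs twice. The corners in the first list contain two new germs, and those in the second list contain only one. So $\kappa$ is attachable and, by Proposition~\ref{prop: hexagon}(ii), $\kappa'$ is still attachable after a hexagon has been attached for $\kappa$.

Attach both hexagons with the same integer $L \geq 20\,\delta(\kappa')$. The relator $\rho' = \rho(\kappa',L)$ is obtained from $\rho = \rho(\kappa,L)$ by inserting the six loops $\gamma_k$. If $q_k$ is the initial subpath of $\rho$ which ends where $\gamma_k$ is inserted, then $\rho'$ is homotopic to
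\[ (q_0\gamma_0q_0^{-1})(q_1\gamma_1q_1^{-1}) \cdots (q_5\gamma_5q_5^{-1})\,\rho. \]
Since $\rho$ and $\rho'$ are now trivial, $q_0 f q_0^{-1} = (q_1gq_1^{-1}) \cdots (q_5gq_5^{-1})$. This gives (ii).
\end{proof}

\section{The limit action}

We now assemble the groups of Theorem~\ref{thm: B}. The action is constructed in Section~\ref{sec: limit trees}. Properties (P) and (D) are proved in Sections~\ref{sec: distortion} and \ref{sec: dense}.

\subsection{The construction} \label{sec: construction}

Consider the following \textit{tasks}. Each can be performed on any stage $X$, and produces a new stage. Elements of $F$ are interpreted through the map $F \to \pi_1(X)$.
\begin{itemize}
\item $\mathsf{B}(g)$, for $g \in F$: straighten $g$ and express it.
\item $\mathsf{R}(s,k)$, for $s \in \{a,b,c,d\}$ and $k \geq 2$: apply Lemma~\ref{lem: roots}.
\item $\mathsf{S}(f,g)$, for $f,g \in F$: apply Lemma~\ref{lem: simple} if $f$ and $g$ are non-trivial in $\pi_1(X)$, and otherwise do nothing.
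\end{itemize}
In case (D), and only then, we also include the following tasks.
\begin{itemize}
\item $\mathsf{D}(f,k)$, for $f \in F$ and $k \geq 1$: straighten $f$, obtaining a loop $VH$. For each initial subpath $\alpha$ of $VH$ whose length is a multiple of $1/k$, attach a new horizontal arc $\beta_\alpha$ of length $1/k$ from the endpoint of $\alpha$ to $o$. Then straighten and express each of the loops $\alpha\beta_\alpha$.
\end{itemize}
There are countably many tasks. Enumerate them and perform them in turn, starting from $X_0$. We obtain stages $X_0 \subseteq X_1 \subseteq X_2 \subseteq \cdots$, where each inclusion is cellular after subdivision. Define
\[ G = \varinjlim \pi_1(X_n). \]
Every generator introduced during a task is expressed during the same task. So the maps $F \to \pi_1(X_n)$ and $F \to G$ are surjective.

\subsection{The trees} \label{sec: limit trees}

\begin{proposition} \label{prop: limit}
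The group $G$ acts on complete $\R$-trees $T_1,T_2$, with base points $o_1,o_2$, such that:
\begin{itemize}
\item[(i)] if a loop $\gamma$ in some $X_n$ represents $g \in G$ then $d(o_i,go_i) \leq \ell_i(\gamma)$, with equality if $\gamma$ is straight;
\item[(ii)] the union of the segments $[o_i,go_i]$ is dense in $T_i$;
\item[(iii)] the action of $G$ on $T_1 \times T_2$ is free.
\end{itemize}
\end{proposition}
\begin{proof}
For $g \in F$, let $|g|_{i,n}$ be the number given by Lemma~\ref{lem: two trees} for the image of $g$ in $\pi_1(X_n)$. Once the task $\mathsf{B}(g)$ has been performed, $g$ is represented by a straight loop, and this loop remains straight in all later stages. By Lemma~\ref{lem: two trees}(i), the sequence $(|g|_{i,n})_n$ is therefore eventually constant. Its eventual value $|g|_i$ only depends on the image of $g$ in $G$, since two elements with the same image in $G$ have the same image in $\pi_1(X_n)$ for large $n$.

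Let $d_i(f,g) = |f^{-1}g|_i$. On any finite subset of $G$, this function agrees with the distance between the corresponding orbit points in one of the trees of $X_n$, for $n$ large. So $d_i$ is a left-invariant pseudometric which satisfies the four point condition. Section~\ref{sec: trees} provides a complete $\R$-tree $T_i$ which satisfies (ii) and in which $d(o_i,go_i) = |g|_i$. Item (i) follows from Lemma~\ref{lem: two trees}(i).

Let $g \in F$ have non-trivial image in $G$. Choose $n$ so large that the sequences associated to $g$ and $g^2$ have reached their eventual values. Since $g$ is non-trivial in $\pi_1(X_n)$, Lemma~\ref{lem: two trees}(ii) gives $|g^2|_i > |g|_i$ for some $i$. So $g$ has no fixed point in $T_i$, which proves (iii).
\end{proof}

We write $\mathbf{o} = (o_1,o_2)$.

\subsection{Distortion} \label{sec: distortion}

In this subsection we are in case (P), so no task $\mathsf{D}(f,k)$ is performed. Give weight 1 to each of $a^{\pm 1}, b^{\pm 1}, c^{\pm 1}, d^{\pm 1}$, and give weight $d(y,\lambda y) \geq 1$ to each $\lambda \in \Lambda - \{1\}$. For $g \in G$, let $\|g\|$ be the least total weight of a product of these elements whose image in $G$ is $g$. The function $\|\cdot\|$ is symmetric and subadditive. For a loop $\gamma$ in any of our complexes, we write $\|\gamma\|$ for its value on the image of $\gamma$ in the final group $G$.

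\begin{proposition} \label{prop: distortion}
We have $\|g\| \leq 1000\, d(\mathbf{o},g\mathbf{o})$ for all $g \in G$.
\end{proposition}
\begin{proof}
Call a complex which occurs during the construction \textit{efficient} if $\|\gamma\| \leq 1000\,\ell(\gamma)$ for all its loops $\gamma$. Since paths are allowed to lie in any subdivision, this notion is not affected by subdividing. Every $g \in G$ is represented by a straight loop in some $X_n$, and this loop has length $d(\mathbf{o},g\mathbf{o})$. So it suffices to show that every $X_n$ is efficient.

Let $\gamma$ be a loop in $X_0$. The $\ell^1$ distance between two points of $\partial Q$ is realised by an arc of $\partial Q$, so we can push $\gamma$ out of the interior of $Q$ without increasing its length. After cancelling backtracks, it is a concatenation of letters and of loops in $Y$. A loop in $Y$ which represents $\lambda$ has length at least $d(y,\lambda y)$. Hence $\|\gamma\| \leq \ell(\gamma)$.

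Each task is a finite sequence of operations of the four kinds below. Let $X$ be efficient, let $X'$ be obtained from $X$ by one of them, and let $\gamma$ be a loop in $X'$.

\smallskip
\textit{Expansions.} A path in the new square with endpoints on the two attached sides can be replaced by a path along these two sides which is no longer. So $\gamma$ is homotopic to a loop in $X$ of length at most $\ell(\gamma)$.

\smallskip
\textit{New loops.} Suppose that $X' = X \vee x$, where $x$ is one of the loops of Lemma~\ref{lem: simple}. The relation in Lemma~\ref{lem: simple}(i) holds in $G$, so $\|x\| \leq 250\,\ell(x)$. After cancelling backtracks, $\gamma$ is a concatenation of loops in $X$ and copies of $x^{\pm 1}$, and the bound follows.

\smallskip
\textit{Hexagons.} Suppose that $X' = X \cup D$, where $D$ is attached along $\rho(\kappa,L)$, and let $\delta = \delta(\kappa) \leq L/20$. Write
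\[ \gamma = \gamma_0\beta_1\gamma_1 \cdots \beta_p\gamma_p, \]
where each $\gamma_j$ is a possibly trivial path in $X$ and each $\beta_j$ is the image of a path in $D$ with endpoints in $\partial D$. By Proposition~\ref{prop: hexagon}(iii), any $\beta_j$ of length less than $L/3$ can be homotoped into $X$ without increasing its length. So we can assume that $\ell(\beta_j) \geq L/3$ for all $j$.

Mark the integer points of the six arcs $e_k^L$ of $\partial D$, including their endpoints. The marked points are mapped to $o$, and every point of $\partial D$ is joined to a marked point by an arc of $\partial D$ of length at most $\delta$. Insert such an arc and its inverse at both ends of each $\beta_j$. This shows that $\gamma$ is homotopic to a product of loops $\gamma_0'\beta_1'\gamma_1' \cdots \beta_p'\gamma_p'$, where the $\gamma_j'$ lie in $X$ and
\[ \sum_j \ell(\gamma_j') \leq \sum_j \ell(\gamma_j) + 2p\delta. \]
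Each $\beta_j'$ is homotopic, across $D$, to an arc of $\partial D$ between two marked points. Such an arc consists of at most $6L$ letters and of some of the loops $\kappa_k^{\pm 1}$, with each $k$ occurring at most once. These loops lie in $X$, so $\|\beta_j'\| \leq 6L + 1000\,\delta$. Therefore
\[ \|\gamma\| \leq 1000 \sum_j \ell(\gamma_j) + p\,(6L + 3000\,\delta). \]
Since $6L + 3000\,\delta \leq 156L \leq 1000\,\ell(\beta_j)$ for each $j$, this is at most $1000\,\ell(\gamma)$.

\smallskip
\textit{Root cylinders.} Suppose that $X' = X \cup Z$, with $s,k,m,r$ as in Lemma~\ref{lem: roots}. Decompose $\gamma$ as above, where now the $\beta_j$ are paths in $Z$ with endpoints on the bottom circle. If $\beta_j$ does not reach the top circle then it can be projected to the bottom circle without increasing its length. So we can assume that $\ell(\beta_j) \geq 2m \geq 2$ for all $j$.

Join the endpoints of each $\beta_j$ to $o$ by arcs of $s$ of length at most $1/2$. As before, we obtain loops $\gamma_j'$ in $X$, with $\sum_j \ell(\gamma'_j) \leq \sum_j \ell(\gamma_j) + p$, and loops $\beta_j'$ in $Z$, with $\ell(\beta_j') \leq \ell(\beta_j) + 1$. Suppose that $\beta_j'$ represents $r^t$ in $\pi_1(Z)$. The retraction of $Z$ to its top circle, which has length $1/k$, does not increase lengths. Hence $|t|/k \leq \ell(\beta_j) + 1$. We can therefore write $r^t = s^q r^i$, with $0 \leq i < k$ and $|q| \leq \ell(\beta_j) + 2$. The relations of Lemma~\ref{lem: roots} hold in $G$, so
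\[ \|\beta_j'\| \leq \ell(\beta_j) + 2 + 250(2m+1) \leq 251\,\ell(\beta_j) + 252. \]
It follows that
\[ \|\gamma\| \leq 1000\sum_j \ell(\gamma_j) + \sum_j \big(251\,\ell(\beta_j) + 1252\big) \leq 1000\,\ell(\gamma), \]
where the last step uses $\ell(\beta_j) \geq 2$.

\smallskip
In every case $X'$ is efficient, so the proposition follows by induction.
\end{proof}

\subsection{Dense orbits} \label{sec: dense}

\begin{proposition} \label{prop: dense}
In case (D), the orbits of $G$ are dense in $T_1 \times T_2$.
\end{proposition}
\begin{proof}
Let $O$ be the closure of $G\mathbf{o}$. Consider the task $\mathsf{D}(f,k)$, and let $g \in G$ be represented by one of the loops $\alpha\beta_\alpha$. By Proposition~\ref{prop: limit}(i), for $i = 1,2$ we have $d(o_i,fo_i) = \ell_i(VH)$ and
\[ d(o_i,go_i) \leq \ell_i(\alpha) + 1/k, \qquad d(go_i,fo_i) \leq d(o_i,fo_i) - \ell_i(\alpha) + 1/k. \]
Let $p_i$ be the point of $[o_i,fo_i]$ at distance $\ell_i(\alpha)$ from $o_i$. It lies on $[o_i,go_i]$ or on $[go_i,fo_i]$, and in either case $d(go_i,p_i) \leq 1/k$. Letting $\alpha$ and $k$ vary, we find that $O$ contains
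\[ \{o_1\} \times [o_2,fo_2] \quad \text{and} \quad [o_1,fo_1] \times \{fo_2\} \]
for every $f \in G$. By Proposition~\ref{prop: limit}(ii), the first inclusion gives $\{o_1\} \times T_2 \subseteq O$, and the second implies that $Go_1$ is dense in $T_1$. Since $O$ is closed and invariant, $O = T_1 \times T_2$. An isometric action with one dense orbit has all its orbits dense.
\end{proof}

\subsection{Proof of Theorems~\ref{thm: A} and \ref{thm: B}}

\begin{proof}[Proof of Theorem~\ref{thm: B}]
Let $G$ be the group of Section~\ref{sec: construction}, with the free action given by Proposition~\ref{prop: limit}. Each $\lambda \in \Lambda$ is represented by a straight loop in $Y$ whose horizontal and vertical lengths are $d(y_1,\lambda y_1)$ and $d(y_2, \lambda y_2)$. So $d(o_i,\lambda o_i) = d(y_i,\lambda y_i)$. It follows that $\Lambda \to G$ is injective, and that the map $\lambda y_i \mapsto \lambda o_i$ extends to an equivariant isometric embedding of $S_i$ in $T_i$.

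The loops $a,b,c,d$ and their powers are straight, so these elements have infinite order in $G$. Since $F \to G$ is surjective, the tasks $\mathsf{B}(g)$ show that $G = \la s_1 \ra \cdots \la s_{22} \ra$. The tasks $\mathsf{R}(s,k)$ provide the roots, so Item i holds. If $f,g \in F$ are non-trivial in $G$ then they were non-trivial when $\mathsf{S}(f,g)$ was performed, which gives Item ii. Item iii follows from Item i and Proposition~\ref{prop: fixed points}.

Property (D) is Proposition~\ref{prop: dense}, so consider case (P). Suppose that $\Lambda$ acts properly. Then only finitely many of the weighted generators have weight below any given bound, and all weights are at least 1. So the balls of $\|\cdot\|$ are finite, and $G$ acts properly by Proposition~\ref{prop: distortion}. Suppose that $\Lambda$ is finitely generated and its action is undistorted. Then there is $K \geq 1$ such that each $\lambda \in \Lambda$ is equal in $G$ to a word of length at most $K d(y,\lambda y)$. The word length $|g|$ of $g \in G$ with respect to $\{a,b,c,d\}$ therefore satisfies
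\[ d(\mathbf{o},g\mathbf{o}) \leq |g| \leq K\|g\| \leq 1000K\, d(\mathbf{o},g\mathbf{o}), \]
and the action of $G$ is undistorted.

It remains to count the groups. After each task, we insert a choice. Let $X$ be the current stage and let $\rho$ be a relator given by Lemma~\ref{lem: express} for the trivial loop. It is homotopic to a word. It is non-trivial in $\pi_1(X)$, since otherwise the aspherical complex $X \cup D$ would be homotopy equivalent to $X \vee S^2$. We can either attach this hexagon, or straighten $\rho$ instead. With the first choice, $\rho = 1$ in $G$. With the second, $\rho$ is represented by a non-trivial straight loop, so $\rho \neq 1$ in $G$ by Proposition~\ref{prop: limit}(i).

These choices only involve hexagons and expansions, so all the arguments above still apply. Distinct sequences of choices give distinct kernels of the surjection $F(a,b,c,d) \to G$. A countable group has only countably many generating quadruples, so we obtain $2^{\aleph_0}$ isomorphism classes.
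\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: A}]
Apply case (P) of Theorem~\ref{thm: B}, with $\Lambda$ trivial and each $S_i$ a single point.
\end{proof}

\begin{remark} \label{rem: not fp}
The group $G$ is not finitely presented. Otherwise its identity map would factor through some $\pi_1(X_n)$. Then $G$ would act freely on the CAT(0) square complex $\widetilde{X}_n$, contradicting Item iii.
\end{remark}

\begin{remark}
In Theorem~\ref{thm: A}, both trees can be taken to be the complete $\R$-tree $U$ in which every point has valence $2^{\aleph_0}$. This tree is unique up to isometry \cite{MNO}, and is the one studied in \cite{Azuelos}. Indeed, glue a copy of $U$, by a fixed base point, to every point of the separable tree $T_i$. The result is complete and has valence $2^{\aleph_0}$ everywhere. The action of $G$ extends by permuting the copies, and the action on the product remains free and undistorted.
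\end{remark}

\end{document}
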